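# Ratner's joining theorem for the Teichmüller horocycle flow and the earthquake flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ergodic joinings of the horocycle flows on strata of Abelian differentials with their Masur–Veech measures. After a translation by the horocycle and real Rel flows, every such joining is SL₂(ℝ)-invariant and affine. In particular, measurable isomorphisms of these flows are linear in period coordinates up to such a translation. We also prove that Thurston's earthquake flow has minimal self-joinings of all orders.

## 1. Introduction

Let $G=\mathrm{SL}_2(\mathbb R)$, $a_t=\mathrm{diag}(e^t,e^{-t})$, $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$, $U=\{u_s\}$ and $P=\{a_tu_s\}$. A *joining* of probability-preserving flows is an invariant measure on their product with the given marginals. Ratner [Ra] proved that isomorphisms and joinings of horocycle flows on $G/\Gamma$ are algebraic. We prove the corresponding theorems for moduli spaces.

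### Setting

As usual, each stratum is replaced by a finite cover which is a manifold and on which the zeros are labelled. Joinings lift to finite covers, so nothing is lost.

Let $M$ be the area-one locus of an affine invariant submanifold, viewed as a connected immersed manifold. Let $\mu$ be its affine probability measure. The cone over $M$ is modelled in period coordinates on $V_{\mathbb C}$, where $V\subset H^1(S,\Sigma;\mathbb R)$. We use the same letter for a surface and its period class.

Let $R\subset V$ consist of the classes with zero absolute periods. This constant space is the kernel of the intersection form $\langle\cdot,\cdot\rangle$ on $V$ [AEM]. Put
$$W_x=\{v\in V:\langle v,\operatorname{Re}x\rangle=\langle v,\operatorname{Im}x\rangle=0\},\qquad \overline W_x=W_x/R .$$

The group $\mathcal C=\mathbb R\times R$ of horocycle and real Rel flows acts almost everywhere by
$$(s,\tau)x=x+s\operatorname{Im}x+\tau.$$
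It preserves $\mu$ and is normalized by the geodesic flow, with $a_t\cdot(s,\tau)=(e^{2t}s,e^t\tau)$.

Call $M$ **admissible** if

1. $\overline W\ne0$ and the top Kontsevich–Zorich exponent $\chi$ on $\overline W$ is simple;
2. every nonzero $\tau\in R$ generates an ergodic flow.

*Every component of every stratum of Abelian differentials of genus at least two, without marked points, is admissible.* This follows from [AV] and [CW, Theorem 1.1]. Condition 2 passes to finite covers, since the invariant σ-algebra upstairs is finite and is preserved by $U$.

By [BDGGS], the orientation double covers of a component of a quadratic stratum also form an admissible locus, provided all singularities have odd order and the complex dimension is at least four. In this case $R=0$.

### Results

**Theorem A.** *Let $M$ be admissible, and let $(Z,\zeta)$ be any ergodic flow on a standard probability space. Let $\lambda=\int\delta_z\otimes\lambda_z\,d\zeta$ be an ergodic joining of $Z$ with the horocycle flow on $(M,\mu)$. Then either $\lambda=\zeta\otimes\mu$, or almost every $\lambda_z$ is finitely supported.*

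**Theorem B.** *Let $M_1$ be any affine invariant submanifold and let $M_2,\dots,M_n$ be admissible. Every ergodic joining of their horocycle flows has the form $(1\times c_2\times\dots\times c_n)_*\omega$, where $c_i\in\mathcal C_i$ and $\omega$ is a $G$-invariant affine measure (see §2.4).*

*In particular, every measure-preserving $U$-equivariant map $M_1\to M_2$ agrees almost everywhere with $c\circ\Phi$. Here $c\in\mathcal C_2$, and $\Phi$ is $G$-equivariant and is linear in period coordinates near almost every point.*

Let $\mathsf E^g$ be the earthquake flow on the bundle of unit-length measured laminations over the moduli space of genus $g\ge2$, with Mirzakhani's measure.

**Theorem C.** *For every ergodic joining of $\mathsf E^{g_1},\dots,\mathsf E^{g_n}$, the coordinates split into independent blocks with the following property. If $i,j$ are in the same block, then $g_i=g_j$ and $x_j=\mathsf E_{s_{ij}}x_i$ almost surely, for a constant $s_{ij}$.*

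*Thus the earthquake flow has minimal self-joinings of all orders. It is its own measurable centralizer, it has no nontrivial factors, and earthquake flows in different genera are disjoint.*

Theorem A needs some condition like 2, as one sees by forgetting a freely moving marked point.

### Previous work

Eskin–Mirzakhani [EM] and Eskin–Mirzakhani–Mohammadi [EMM] classified $P$-invariant measures and orbit closures in a stratum. Brown–Eskin–Filip–Rodriguez Hertz [BEFR] extended this to products of strata. Baron [Ba] developed the Hodge theory and local geometry of $G$-invariant measures on products. Zhang [Zh] classified the invariant subvarieties that join two strata. All of these results assume invariance under $P$ or $G$. Ours assume invariance under $U$ only.

For $U$, classification results were known in rank one loci [EMaM, BSW, CWY]. In higher rank, Ratner's orbit-closure and genericity theorems are false [CSW]. Solan has announced that expanding horocycle arcs in a stratum equidistribute; we do not use this. Arana-Herrera and Wright [AW] showed that the earthquake flow is its own normalizer among *continuous* orbifold automorphisms. To my knowledge, the measurable centralizer was not known for any stratum, or for the earthquake flow, in any genus $g\ge2$.

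### Method

Ratner's proof uses polynomial divergence of nearby orbits, which is unavailable here. We first use a Margulis function, as in [EMM], to show that nonatomic fibres $\lambda_z$ of a non-product joining have positive dimension. This supplies close pairs of points at a positive proportion of scales. We then follow such a pair only at the horocycle times when the top Oseledets line has returned to its original length.

This adapts the exponential drift of Benoist–Quint [BQ] and [EM] to a measure with no geodesic invariance. A telescoping entropy estimate, of a kind familiar from random walks, replaces the local limit theorem of [BQ]. The passage from finite joinings to $P$-invariance follows Ratner. The use of relative products in Proposition 4.4 follows [CW].

## 2. Quoted results

We transport cohomology classes flatly along $G$-orbits and straight segments without changing notation. The group $G$ also acts on $v=v_1+iv_2\in V_{\mathbb C}$ through $\mathbb C=\mathbb R^2$. The symbol $x+v$ denotes the endpoint of a straight segment, so $g(x+v)=gx+gv$. Constants in $\lesssim$ and $\asymp$ depend only on $M$ unless a subscript indicates otherwise.

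### 2.1. The norm

Let $\|v\|_x=\sup_\gamma|v(\gamma)|/|x(\gamma)|$, where $\gamma$ ranges over saddle connections. This norm is continuous and defines a complete metric [AGY, §2.2.2]. Along a path of length $\ell$ it changes by a factor at most $e^\ell$ [AG, Proposition 5.5]. Integrating along a line shows that $x+v$ exists when $\|v\|_x<1$, and that
$$1-\|v\|_x\le \|\cdot\|_{x+v}/\|\cdot\|_x\le(1-\|v\|_x)^{-1}.\tag{2.1}$$
The definition gives
$$\|v\|_{gx}\le\|g\|\,\|v\|_x,\qquad \|gv\|_{gx}\le\|g\|^2\|v\|_x .\tag{2.2}$$
In particular, $e^t\|v\|_{a_{\pm t}x}$ is nondecreasing in $t$.

Put $|v|_x=\min_{\tau\in R_{\mathbb C}}\|v+\tau\|_x$. For real $v,w$ of norm $1/3$, the four surfaces $x\pm v\pm iw$ have positive area. Adding their areas in pairs gives $|\langle v,w\rangle|<1$. Hence in general
$$|\langle v,w\rangle|\lesssim|v|_x|w|_x.\tag{2.3}$$

Let $d(x,x')=\min(\frac12,\inf\{\|v\|_x:x'=x+v\})$. Let $\iota(x)\le\frac12$ be the largest radius of an open ball on which $v\mapsto x+v$ is injective. By (2.2),
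$$d(gx,gx')\ge\|g\|^{-2}d(x,x'),\qquad \iota(gx)\ge\|g\|^{-2}\iota(x).\tag{2.4}$$

### 2.2. Recurrence

Put $\mathcal A_tf(x)=\int_0^1f(a_tu_rx)\,dr$. By [EMM, Proposition 2.13], applied to the empty submanifold, there are a constant $b$ and a locally bounded function $h\ge1$ with relatively compact sublevel sets such that, for every $\epsilon>0$,
$$\mathcal A_th\le\epsilon h+b\quad\text{for all large }t.\tag{2.5}$$
That reference uses circle averages. These control ours, because $a_tu_r$ is a bounded element times $a_t$ times a rotation.

As usual, (2.5) implies $h\in L^1(\mu)$. Iterating (2.5) shows that each $x$ is moved into a fixed compact set by some $g$ with $\log\|g\|\lesssim1+\log h(x)$. By (2.4), therefore, $\iota\gtrsim h^{-N}$ for some $N$.

### 2.3. The cocycle

Forni [Fo, §2] proved that the logarithmic derivative of the Hodge norm on $\overline W$ along $a_t$ is bounded in absolute value by a continuous function that is everywhere less than $1$. The spectrum of $\overline W$ is symmetric, so $0<\chi<1$ for admissible $M$.

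On compact sets, $|\cdot|_x$ is comparable to the Hodge norm, and $\|\cdot\|_x$ is comparable on $R$ to a fixed norm. Consequently, if $a_tx$ returns to a compact set at arbitrarily large times, then
$$e^t\|v\|_{a_tx}\uparrow\infty\qquad\text{for all }v\in V\setminus\mathbb R\operatorname{Re}x.\tag{2.6}$$

By [EFW, Theorem 1.2], the algebraic hull of the cocycle on $V/R$ is $\mathrm{SL}_2\times\mathrm{Sp}(\overline W)$. This group is connected. Hence it fixes each member of any measurable $G$-equivariant finite family of tensors or of subspaces in a tensor construction.

### 2.4. Products of strata

Let $\omega$ be an ergodic $P$-invariant probability measure on a product of area-one strata. By [BEFR, Theorem 1.3.3], $\omega$ is $G$-invariant and belongs to the smooth measure class of an immersed submanifold. In particular it is mixing under $U$, by Howe–Moore.

The local quadric model [Ba, Lemma 6.1] then gives a partition of the factors into *blocks* $J$ with the following property. Near almost every point, $\omega$ is equivalent to smooth volume on
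$$\prod_J\{v\in L_J\otimes\mathbb C:\ \text{area}(v)=1\}.$$
Here $L_J$ is a real subspace of the period space of the factors in $J$, and the intersection forms of these factors agree on $L_J$. We call such an $\omega$ *affine*.

We also use the fixed part theorem [Ba, Theorem 5.5]. It states that, over $\omega$, the Hodge components of a measurable $G$-equivariant tensor in absolute cohomology are $G$-equivariant.

## 3. Three lemmas

From now on $M$ is admissible. For almost every $x$ we have $W_x=E(x)\oplus W_x^<$. Here $E(x)$ is the Oseledets line of exponent $\chi$, and
$$W^<_x=\{w\in W_x:\limsup_{t\to\infty} t^{-1}\log\|w\|_{a_tx}<\chi\}\supset R .$$
Let $\pi_x$ be the projection onto $E(x)$ along $W_x^<$.

**Lemma 3.1.** *For almost every $q$ and every $(w_1,w_2)\in W_q^2\setminus R^2$, we have $\pi_{u_rq}(w_1+rw_2)\ne0$ for almost every $r$.*

*Proof.* We use Furstenberg's maximal mass argument. The space $W^<_{gq}$ depends only on the direction of the top row $\xi$ of $g$. For almost every direction, the condition $\xi_1w_1+\xi_2w_2\in W^<_{gq}$ defines a hyperplane in $\mathbb R^2\otimes\overline W_q$, and hence a point of the dual projective space. Let $\nu_q$ be the law of this point when the direction is uniform. For each subspace $L$ of the dual and each $g\in G$,
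$$\nu_q(L)=\int_{\mathrm{SO}(2)}\nu_{gkq}(gkL)\,dk .$$

Suppose that $\nu_q$ charges proper subspaces for a positive measure set of $q$, and take the least dimension for which this happens. Distinct subspaces of this dimension have null intersection. So their maximal mass $m(q)$, when positive, is attained by only finitely many of them.

The identity gives $m(q)\le\int m(gkq)\,dk$, and invariance of $\mu$ forces equality. Thus $m$ is constant and the finite set of maximizers is $G$-equivariant. This contradicts §2.3, since the hull is irreducible on $\mathbb R^2\otimes\overline W$. So $\nu_q$ charges no hyperplane, which is the assertion. ∎

**Lemma 3.2.** *A $U$-invariant probability measure on the total space of $\overline W$ that projects to $\mu$ is carried by the zero section.*

*Proof.* Otherwise, by ergodicity of $\mu$, there is such a measure that gives no mass to the zero section. Let $(x,w)$ have this law. Put $q=a_{-t}x$, and let $r$ be independent and uniform in $[0,1]$.

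For almost every $q$, the measure of $\{r:\|\pi_{u_rq}w\|_q<\epsilon|w|_q\}$ tends to zero with $\epsilon$, uniformly in $w\ne0$. If it did not, a limit of unit vectors would violate Lemma 3.1. Since $q$ and $u_rq$ have law $\mu$, Oseledets' theorem gives
$$t^{-1}\log\big(|w|_{a_tu_rq}/|w|_q\big)\to\chi\quad\text{in probability.}$$
But $a_tu_rq=u_{e^{2t}r}x$, so the law of the numerator does not depend on $t$. Hence $t^{-1}\log|w|_{a_{-t}x}\to-\chi$. This means that $w\in E(x)$, where we identify $E(x)$ with its image in $\overline W_x$.

Take the lower median of the length of $w$ conditional on $x$. This gives a nonzero measurable section $\mathbf e(x)\in E(x)$, defined up to sign, with $\mathbf e(u_sx)=\mathbf e(x)$. By ergodicity such a section is unique up to a constant. Therefore $\mathbf e(a_tx)=e^{ct}\mathbf e(x)$ for some $c$, and recurrence forces $c=-\chi$.

Let $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The function $|\langle\mathbf e(x),\mathbf e(Jx)\rangle|$ is $a_t$-invariant, so it equals a constant $k$. The line $E(Jx)$ is the bottom Oseledets line at $x$, and so it pairs nontrivially with the top one. Thus $k>0$.

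Fix a typical $x$. Then $\mathbf e(gx)$ is a function $\mathbf e_x(\xi)$ of the bottom row $\xi$ of $g$, positively homogeneous of degree $\chi$. The bottom row of $Jg$ is the top row of $g$. It follows that
$$\langle\mathbf e_x(1,r),\mathbf e_x(1,r')\rangle^2=k^2|r-r'|^{2\chi}\quad\text{for almost all }r,r'.$$
The left side is a kernel of finite rank. But the functions $|\cdot-r'|^{2\chi}$ are linearly independent: since $0<2\chi<2$, each fails to be smooth exactly at $r'$. This is a contradiction. ∎

For a joining $\lambda$ of $Z$ with $M$ and $c\in\mathcal C$, write $c\lambda=(1\times c)_*\lambda$.

**Lemma 3.3.** *If $c\lambda=\lambda$ for some $c\neq0$, then $\lambda$ is the product joining.*

*Proof.* The measures $\lambda_z$ are $c$-invariant and average to $\mu$. So it suffices to show that $c=(s,\tau)$ is ergodic.

The spectral type of $\mathcal C$ on $L^2_0(\mu)$ is quasi-invariant under the flow $(\xi,\ell)\mapsto(e^{2t}\xi,e^t\ell)$ on $\mathbb R\times R^*$. An orbit meets $\{s\xi+\ell(\tau)\in2\pi\mathbb Z\}$ at only countably many times, unless $s\xi=\ell(\tau)=0$. By Fubini, a $c$-invariant function is therefore invariant under both $\mathbb R(s,0)$ and $\mathbb R(0,\tau)$. One of these flows is ergodic. ∎

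## 4. Isolation of the diagonal

**Proposition 4.1.** *There are $\kappa,C_0>0$ such that every ergodic self-joining $\omega$ of the horocycle flow on $M$ is either the graph of an element of $\mathcal C$, or satisfies $\omega\{d\le\delta\}\le C_0\delta^\kappa$ for all $\delta>0$.*

*Proof.* Fix $0<\kappa\le\min(\frac14,\frac1{2N})$ and put $F(x,x')=h(x)^{1/2}d(x,x')^{-\kappa}$.

*Step 1: for some $t\ge1$ and $C$, the diagonal action satisfies*
$$\mathcal A_tF\le\tfrac12F+Ch.\tag{4.1}$$
For $\|v\|_x=1$ let
$$\psi_t(x,v)=\int_0^1\big(e^t\|v_1+rv_2\|_{a_tu_rx}\big)^{-2\kappa}dr .$$
The integrand is nonincreasing in $t$. If $r_0\in[0,1]$ minimizes $\|v_1+rv_2\|_x$, the triangle inequality gives $\|v_1+rv_2\|_x\gtrsim|r-r_0|$. So the integrands are uniformly integrable, $\psi_t$ is continuous, and $\psi_t\lesssim1$.

For every $x$, the ray $a_tu_rx$ is recurrent for almost every $r$, by (2.5) and Fatou's lemma. If $v\notin\mathbb Rx$, then $v_1+rv_2\in\mathbb R\operatorname{Re}(u_rx)$ for at most two values of $r$. In that case $\psi_t(x,v)\downarrow0$ by (2.6).

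Let $D_x$ be the differential of area at $x$. The condition $|D_xv|\le\|v\|_x=1$ is closed and excludes $v=\pm x$. By Dini's theorem, $\psi_t\to0$ uniformly for such $v$ and for $x$ in a compact set.

For these $v$ and all large $t$, it follows that
$$(\mathcal A_th/h)\,\psi_t\le\tfrac14\quad\text{on all of }M.$$
Indeed, (2.5) makes the first factor small outside a large compact set. On that set the first factor is bounded and the second is small. Fix such a $t$, and put $\Lambda=4e^{2t}\ge\|a_tu_r\|^2$.

Suppose that $x'=x+v$ with $\|v\|_x=d(x,x')<\Lambda^{-2}\iota(x)$. Equality of areas gives $|D_xv|=|\langle v_1,v_2\rangle|\le\|v\|_x$. For $g=a_tu_r$, (2.2) and (2.4) give
$$d(gx,gx')=\|gv\|_{gx}\ge e^t\|v_1+rv_2\|_{gx}.$$
Cauchy–Schwarz now yields $\mathcal A_tF\le F/2$.

In the remaining case $d(gx,gx')\ge\Lambda^{-3}\iota(x)$. Then $\mathcal A_tF\le C'h^{1/2}\iota^{-\kappa}\le Ch$. This proves (4.1).

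*Step 2: iteration.* We may assume that $\omega$ is not the diagonal. From (4.1),
$$\mathcal A_t^nF\le2^{-n}F+C\sum_{j=1}^n2^{1-j}\mathcal A_t^{n-j}h .$$
Evaluate this at $a_{-nt}y$, where $y=(x,x')$ is $\omega$-typical, and put $T=e^{2nt}$.

For $j<n$, the value $\mathcal A_t^{n-j}f(a_{-nt}y)$ is a mixture of averages of $f(a_{-jt}u_sy)$ over subintervals of $[0,2T]$ of length $T$. Apply Birkhoff's theorem to truncations of $F$, and to the integrable function $\sum_j2^{1-j}h\circ a_{-jt}$. The left side then has lower limit at least $\int F\,d\omega$. The last term on the right has upper limit at most $C_0:=4C\int h\,d\mu$; the summand $j=n$ tends to zero because $h(a_{-nt}x)=e^{o(n)}$.

If $\int F\,d\omega\le C_0$, Markov's inequality gives the required bound. Otherwise $\liminf2^{-n}F(a_{-nt}y)>0$. Then $d(a_{-nt}x,a_{-nt}x')$ decays exponentially, while $\iota(a_{-nt}x)\ge e^{-o(n)}$.

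By injectivity, for large $n$ the short vectors joining these pairs are carried to one another by $a_{-t}$. So there is a unique $v$ such that $x'=x+v$ and $\|a_{-nt}v\|_{a_{-nt}x}$ decays exponentially. By (2.2), $v$ is real. Equality of areas then gives $v=s\operatorname{Im}x+w$ with $w\in W_x$.

By uniqueness, $s$ and $w$ are $U$-invariant. Lemma 3.2 gives $w\in R$, and ergodicity makes $(s,w)$ constant. Thus $\omega$ is the graph of $(s,w)\in\mathcal C$. ∎

By ergodicity, the fibres $\lambda_z$ of an ergodic joining are either nonatomic, or uniform on a fixed finite number of points. In the second case we call $\lambda$ *finite*.

**Corollary 4.2.** *Let $\lambda,\lambda'$ be ergodic joinings of $Z$ with $M$, and put $\omega=\int\lambda_z\otimes\lambda_z'\,d\zeta$. Assume either that $\lambda'\notin\mathcal C\lambda$, or that $\lambda'=\lambda$ is neither finite nor the product. Then $(a_t\omega)\{d\le\delta\}\le C_0\delta^\kappa$ for all $t$ and $\delta$.*

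*Proof.* Almost every ergodic component of $\lambda\times_Z\lambda'$ has marginals $\lambda$ and $\lambda'$. If its projection to $M^2$ is the graph of $c$, then $\lambda'=c\lambda$. This is excluded in the first case. In the second case it forces $c=0$ by Lemma 3.3, and the diagonal is $\omega$-null. Since $a_t$ normalizes $U$ and $\mathcal C$, the bound of Proposition 4.1 applies to almost every ergodic component of $a_t\omega$. ∎

**Lemma 4.3.** *An affine measure is the product of its marginals on the blocks. Let $\omega$ be a non-product affine joining of some $M'$ with $M$. Then each local space $L$ is the graph of a linear surjection $V'\to V$ preserving the intersection forms, and $\omega$ is finite over $M'$.*

*Proof.* The product of the block marginals is ergodic, because they are mixing. By the local description it is not singular to the given measure. So the two measures are equal.

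A non-product joining of two factors therefore has one block. The space $L\subset V'\oplus V$ projects onto both summands, because the marginals are the affine measures. If $(0,\tau)\in L$, equality of the two forms gives $\tau\in R$. For small such $\tau$, the $U$-ergodic measures $\tau\omega$ and $\omega$ are not singular, so they are equal. Lemma 3.3 gives $\tau=0$. Thus $L$ is a graph, and the fibres of $\omega$ have atoms. ∎

**Proposition 4.4.**

(a) *Suppose that the flow on $Z$ is the restriction to $U$ of a measure-preserving action of $P$. For every finite ergodic joining $\lambda$ of $Z$ with $M$, some $c\lambda$ is $P$-invariant.*

(b) *A $P$-invariant sub-σ-algebra $\mathcal I$ of $(M,\mu)$ with nonatomic conditional measures is trivial.*

*Proof.* Let $\lambda,\lambda'$ be ergodic joinings with $k$-point fibres, and let $f,f':Z\to M$ select atoms of them. Choose $\delta$ with $C_0\delta^\kappa<1/(2k^2)$. Corollary 4.2 shows that
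$$\zeta\{d(f,f')\le\delta\}\ge\tfrac12\ \Longrightarrow\ \lambda'\in\mathcal C\lambda.\tag{4.2}$$
Convergence in measure is a separable topology. So the finite ergodic joinings form only countably many $\mathcal C$-orbits.

(a) The map $a_tfa_{-t}$ selects atoms of $a_t\lambda$, and it tends to $f$ in measure as $t\to0$. By (4.2), $a_t\lambda=c(t)\lambda$ for small $t$, and hence for all $t$. By Lemma 3.3, $c(t)$ is unique. Therefore
$$c(t)+a_t\cdot c(1)=c(t+1)=c(1)+a_1\cdot c(t).$$
Thus $c(t)=(a_t-1)c_0$, where $c_0=(a_1-1)^{-1}c(1)$. The joining $(-c_0)\lambda$ is $P$-invariant.

(b) If $\lambda$ and $c\lambda$ are both finite and $P$-invariant, then $a_1\cdot c-c$ fixes $\lambda$, so $c=0$. With Lemma 4.3, this shows that $M$ has only countably many non-product affine self-joinings, all of them finite.

The relative product $\mu\times_{\mathcal I}\mu$ is $P$-invariant. By §2.4 it is a countable convex combination of these joinings and $\mu\otimes\mu$. Its fibres are nonatomic, so it equals $\mu\otimes\mu$. Hence $\mathcal I$ is trivial. ∎

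## 5. Leafwise measures

Let $M^*$ be the conull $P$-invariant set of $x$ such that:

- $a_{-t}x$ returns to a compact set at arbitrarily large times $t$;
- $t^{-1}\log\|\tau\|_{a_{-t}x}\to0$ for all nonzero $\tau\in R$;
- $\Pi(x)=\{v\in V:\limsup t^{-1}\log\|v\|_{a_{-t}x}\le-\chi\}$ has dimension two.

The plane $\Pi(x)$ contains $\operatorname{Im}x$, and it is isotropic by (2.3). The formula $E(x)=\Pi(x)\cap W_x$ extends $E$ to a $P$-invariant line field on $M^*$.

Let $x\in M^*$ and $v\in\Pi(x)\oplus R$. Then $\|a_{-t}v\|_{a_{-t}x}\to0$, so $x+v=a_t(a_{-t}x+a_{-t}v)$ exists. It has area one. By (2.1) it lies in $M^*$ and has the same $\Pi$, and by isotropy it has the same $E$. Backward recurrence shows that $x+v\ne x$ when $v\ne0$.

Fix an ergodic joining $\lambda$ of $Z$ with $M$. Give $Z$ a Polish topology and denote its flow also by $u_s$. Put
$$X=\{(z,x,\mathbf e):x\in M^*,\ \mathbf e\in E(x)\setminus0\},\qquad \tilde\lambda=\lambda\otimes\frac{d\mathbf e}{|\mathbf e|}.$$
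The flow $u_s(z,x,\mathbf e)=(u_sz,u_sx,\mathbf e)$ preserves $\tilde\lambda$. It commutes with the free Borel action of $\mathcal B=\mathcal C\times\mathbb R$ given by
$$(s,\tau,\beta)\cdot(z,x,\mathbf e)=(z,\ x+s\operatorname{Im}x+\tau+\beta\mathbf e,\ \mathbf e).$$

Let $\eta_p$, for $p\in X$, be the leafwise measures of $\tilde\lambda$ for this action; see [EL, §6] and [BQ, I, §4]. They are Radon measures on $\mathcal B$, defined up to scale. The construction applies although $\tilde\lambda$ is infinite: multiply by a positive continuous integrable function of $\|\mathbf e\|_x$, and afterwards divide it out on each leaf. The standard properties are:

- **(L1)** On a conull set, $\eta_{b\cdot p}$ is the translate of $\eta_p$ by $-b$ whenever both points belong to that set.
- **(L2)** The measures are equivariant under rescaling of $\mathbf e$, and $\eta_{u_sp}=\eta_p$. We may arrange that the last identity holds everywhere.
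- **(L3)** If almost every $\eta_p$ is invariant, or quasi-invariant, under a fixed one-parameter subgroup of $\mathcal B$, then so is $\tilde\lambda$.

Let $\Lambda_p\subset\mathcal B$ be the closed subgroup of translations that multiply $\eta_p$ by a constant.

**Proposition 5.1.** *If $\lambda$ is not the product, then $\Lambda_p$ is discrete almost everywhere.*

*Proof.* By (L2), the identity component of $\Lambda_p$ defines a $U$-equivariant subspace $L(z,x)\subset\mathcal C\oplus E(x)$. Its dimension, and its intersection with $\mathcal C$, are almost surely constant. If $c\in L\cap\mathcal C$, then $c\lambda$ is equivalent to $\lambda$ by (L3). By ergodicity they are equal, and Lemma 3.3 gives $c=0$.

Suppose that $L\ne0$. Then $L$ is the graph of an equivariant linear map $E(x)\to\mathcal C$. Every $U$-equivariant linear map from $E(x)$ to a fixed normed space, defined over $\lambda$, must vanish. Otherwise the two vectors whose images have norm one would define a measure forbidden by Lemma 3.2. So $L=E(x)$.

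The logarithm of the factor by which $L$ multiplies $\eta_p$ is another such linear map, and it vanishes too. By (L3), $\tilde\lambda$ is invariant under the flow
$$T_\beta(x,\mathbf e)=(x+\beta\mathbf e,\mathbf e),$$
which fixes $z$. Its projection $\tilde\mu=\mu\otimes d\mathbf e/|\mathbf e|$ is therefore invariant as well.

Let $\mathcal I$ be the σ-algebra of subsets of $M$ whose lifts are $T_\beta$-invariant modulo $\tilde\mu$. It is $P$-invariant, since $u_s$ and $(x,\mathbf e)\mapsto(a_tx,e^t\mathbf e)$ commute with $T_\beta$ and preserve $\tilde\mu$.

The conditional measures of $\mathcal I$ are nonatomic. Otherwise the factor map would be injective on a set $D$ of positive measure. For small $\beta\ne0$, the lift of $D$ meets its $T_\beta$-image in positive measure. This gives distinct points $x,x+\beta\mathbf e\in D$ with the same image, which is impossible. By Proposition 4.4(b), $\mathcal I$ is trivial.

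For bounded $f(z)$, the measure $f\tilde\lambda$ is $T_\beta$-invariant and projects to $\mathbb E_\lambda(f\mid x)\,\tilde\mu$. So $\mathbb E_\lambda(f\mid x)$ is $\mathcal I$-measurable, and hence constant. This makes $\lambda$ the product, a contradiction. ∎

## 6. Proof of Theorem A

Assume that $\lambda$ is neither finite nor the product. We will contradict Proposition 5.1.

### 6.1. Boxes

For $q\in M$ and $t\ge0$ put
$$[w]_q=|\langle w,\operatorname{Re}q\rangle|+|\langle w,\operatorname{Im}q\rangle|,\qquad \alpha_t(q)=\max\Big(1,\sup_{0\ne w\in W_q}\frac{\|w\|_{a_tq}}{\|w\|_q}\Big)\le e^t .$$
Splitting off the tautological part of $w\in V_{\mathbb C}$ and using (2.2) and (2.3) gives
$$\|w\|_{a_tq}\lesssim e^t[w]_q+\alpha_t(q)\|w\|_q.\tag{6.1}$$

For $x\in M$ and $v\in V_{\mathbb C}$, write $q=a_{-t}x$ and $\bar v=a_{-t}v$. Define a norm
$$N_t(x,v)=\max\big(e^{2t}[\bar v]_q,\ e^t\alpha_t(q)|\bar v|_q,\ e^t\|\bar v\|_q\big).$$
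Its three terms control divergence, at horocycle times of order $e^{2t}$, in the tautological, absolute and relative directions respectively. For $0<\delta\le1$ put
$$N_t^\delta(x,v)=\max\big(N_t(x,v),\|v\|_x/\delta\big),\qquad B_t(x,\rho)=\{x+v\in M:N_t^\delta(x,v)\le\rho\}.$$

**Lemma 6.1.** *The following hold uniformly in $t$ and $\delta$.*

(a) *If $|t-t'|\le1$, then $N_{t'}(x,\cdot)\asymp N_t(x,\cdot)$.*

(b) *If $x'=x+v\in M$ and $N_t^\delta(x,v)\le\frac12$, then $\alpha_t(a_{-t}x')\asymp\alpha_t(q)$ and $N_t(x',\cdot)\asymp N_t(x,\cdot)$. The same holds for $N_t^\delta$.*

(c) *There is $\rho_0>0$ such that for $\rho\le\rho_0$, $0<\sigma\le1$, any $x'\in M$ and any probability measure $\nu$,*
$$\int\frac{\mathbf 1[x'\in B_t(x,\rho)]}{\nu(B_t(x,\sigma\rho))}\,d\nu(x)\lesssim_\sigma1 .$$

*Proof.* Part (a) follows from (2.2).

(b) Put $q'=q+\bar v$. By (2.1), the norms at $q,q'$ agree up to a factor $2$, and so do those at $x,x'$. By (2.3),
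$$\big|[w]_{q'}-[w]_q\big|\lesssim|w|_q|\bar v|_q\lesssim e^{-t}\alpha_t(q)^{-1}|w|_q.\tag{6.2}$$
Apply (6.1) at $q$ to $w\in W_{q'}$, and at $q'$ to $w\in W_q$. This gives $\alpha_t(q')\asymp\alpha_t(q)$. So the last two terms of $N_t$ change by bounded factors. By (6.2), the first term changes by at most a constant times the second.

(c) By (b), each $x$ that contributes has the form $x'+v$ with $N_t^\delta(x',v)\lesssim\rho$. A ball in a normed space of fixed dimension is covered by $O_\sigma(1)$ sets whose diameter is a small constant times $\sigma$ times its radius. Using (b) again, the contributing points split into $O_\sigma(1)$ sets $D$ such that $D\subset B_t(x,\sigma\rho)$ for all $x\in D$. Each $D$ contributes at most $1$. ∎

### 6.2. Pairs at many scales

Define $t_n$ by $e^{2t_n}=2^n$, and fix $\rho\le\rho_0$ and $\delta$. Choose $(z,x)$ with law $\lambda$. Then choose $x'$ according to $\lambda_z$ conditioned on $B^n:=B_{t_n}(x,\rho)$. Call the resulting law $\mathbb P_n$. By Lemma 6.1(c), the law of $(z,x')$ is $\lesssim\lambda$.

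**Lemma 6.2.** *There is $c_1>0$, depending only on $M$, with the following property. For a set of $n$ of positive lower density, with $\mathbb P_n$-probability at least $c_1$,*
$$x'=x+v,\qquad\|v\|_x\le\delta,\qquad c_1\rho\le N_{t_n}(x,v)\le\rho.\tag{6.3}$$

*Proof.* Let $Q_n=\lambda_z(B^n)/\lambda_z(B^n\cap B^{n+1})\ge1$. By Lemma 6.1(a), the intersection contains $B_{t_n}(x,\sigma\rho)$ for a fixed $\sigma$. Integrating Lemma 6.1(c) over $x'$ gives $\mathbb EQ_n\lesssim1$.

If $x'\in B^n$, then $d(a_{-t_n}x,a_{-t_n}x')\le e^{-t_n}$. Corollary 4.2 therefore gives $\mathbb E\lambda_z(B^n)\le C_0e^{-\kappa t_n}$. Also,
$$\sum_{k<n}\log Q_k\ge\log\lambda_z(B^0)-\log\lambda_z(B^n).$$
By the Borel–Cantelli and Fatou lemmas,
$$\liminf_n\frac1n\sum_{k<n}\mathbb E\log Q_k\ge\kappa t_1 .$$
Since $\log Q\le\sqrt{Q-1}$, Cauchy–Schwarz gives
$$(\mathbb E\log Q_k)^2\le\mathbb EQ_k\cdot\mathbb E(1-Q_k^{-1})\lesssim\mathbb P_k(x'\notin B^{k+1}).$$
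So the last probability exceeds a positive constant, depending only on $M$, on a set of $k$ of positive lower density. By Lemma 6.1(a), a point of $B^k\setminus B^{k+1}$ satisfies (6.3). ∎

### 6.3. Return times

Let $Y=\{(z,x,\mathbf e)\in X:1\le\|\mathbf e\|_x\le2\}$, and normalize $\tilde\lambda$ so that $\tilde\lambda(Y)=1$. For $p\in Y$ and $\theta\in[0,1]$ put
$$I_n(p,\theta)=\{r\in[-\theta,1-\theta]:u_{2^nr}p\in Y\}.$$
Let $m_n(p,\theta)$ be normalized Lebesgue measure on this set. The set may be very small, but it is usually evenly spread.

**Lemma 6.3.** *Let $p$ have law $\tilde\lambda|_Y$, and let $\theta$ be independent and uniform.*

(a) *If $r$ is chosen with law $m_n(p,\theta)$, then $u_{2^nr}p$ has law $\tilde\lambda|_Y$.*

(b) *Along a set of $n$ of density one, the Lévy distance from $m_n(p,\theta)$ to Lebesgue measure on $[-\theta,1-\theta]$ tends to zero in probability.*

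*Proof.* Put $f_n=\int_0^1\mathbf 1_Y\circ u_{2^nr}\,dr$. The point $p_0=u_{-2^n\theta}p$ has law $f_n\tilde\lambda$. Given $p_0$, both $\theta$ and $\theta+r$ are uniform on $\{r'\in[0,1]:u_{2^nr'}p_0\in Y\}$. This proves (a).

The probability density $f_n$ is at most $1$. By (2.2), it is supported on a set of $\tilde\lambda$-measure $O(n+1)$. Hence
$$0\le H_n:=-\int f_n\log f_n\,d\tilde\lambda\le\log(n+1)+O(1).$$
Let $\epsilon_n=\|f_n\circ u_{2^n}-f_n\|_1$. Since $f_{n+1}=\frac12(f_n+f_n\circ u_{2^n})$, Pinsker's inequality gives $H_{n+1}-H_n\ge\epsilon_n^2/8$. Thus $\sum_{k<n}\epsilon_k^2=O(\log n)$. So there is a set of $n$ of density one along which $\epsilon_{n-k}\to0$ for every fixed $k$.

Divide $[-\theta,1-\theta]$ into $2^k$ equal intervals, numbered from $0$. The $m_n$-mass of the $j$-th is
$$2^{-k}f_{n-k}(u_{j2^{n-k}}p_0)/f_n(p_0).$$
Its expected distance from $2^{-k}$ is $2^{-k}\|f_{n-k}\circ u_{j2^{n-k}}-f_n\|_1$, which is at most $\epsilon_{n-k}$. This proves (b). ∎

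### 6.4. Choice of configurations

Fix $\epsilon>0$, small in terms of $M$ only. By the theorems of Lusin and Egorov, choose a compact set $K\subset M^*$ with $\mu(K)>1-\epsilon$ such that:

- Lemma 3.1 holds at every point of $K$;
- $E$ and $\pi$ are continuous on $K$;
- the Oseledets limits are uniform on $K$.

As $t\to\infty$, uniformly for $q\in K$, $\mathbf e\in E(q)$ and $w\in W_q$, we then have
$$\alpha_t(q)\to\infty,\qquad\|\mathbf e\|_{a_tq}\asymp_K\alpha_t(q)\|\mathbf e\|_q,\qquad\|w-\pi_qw\|_{a_tq}=o(\alpha_t(q))\|w\|_q.\tag{6.4}$$

By Proposition 5.1 and Lusin's theorem, there are $\rho_1>0$ and a compact set $\mathcal K\subset Y$ of measure $1-O(\epsilon)$, symmetric under $\mathbf e\mapsto-\mathbf e$, on which:

- $x\in K$ and $1+\epsilon\le\|\mathbf e\|_x\le2-\epsilon$;
- $\eta$ is continuous and (L1) holds;
- $\Lambda_p$ has no nonzero element of norm at most $\rho_1$.

Finally fix $\rho$, small in terms of $K$, $\epsilon$ and $\rho_1$.

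Given $n$, call $(z,x,\mathbf e)$ *good* if it lies in $\mathcal K$ and $a_{-t_n}x\in K$. The points of $Y$ that are not good have measure $O(\epsilon)$. Call $r\in[-1,1]$ *good for $p$* if $u_{2^nr}p$ is good.

Choose $(z,x,x')$ with law $\mathbb P_n$, and choose $\mathbf e$ so that $p=(z,x,\mathbf e)$ has law $\tilde\lambda|_Y$. Take $\mathbf e'\in E(x')$ with $\|\mathbf e'\|_{x'}=\|\mathbf e\|_x$ and a random sign. Then $p'=(z,x',\mathbf e')$ has law $\lesssim\tilde\lambda|_Y$. Choose $\theta$ independently and uniformly.

We now apply Lemmas 6.2 and 6.3 and Markov's inequality. The exceptional events below have total probability $O(\epsilon)+o(1)$, which is less than $c_1$. So for every $\delta$ there are arbitrarily large $n$ and configurations such that:

1. (6.3) holds, and $p,p'$ are good;
2. $m_n(p,\theta)$ gives mass at least $3/4$ to the $r$ that are good for $p$, and likewise for $p'$;
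3. both of these measures are within $\delta$ of Lebesgue measure on $[-\theta,1-\theta]$.

Take a sequence of such configurations with $\delta\to0$ and $n\to\infty$. All limits below refer to this sequence.

Exchanging $p$ and $p'$ if necessary, assume $|I_n(p,\theta)|\ge|I_n(p',\theta)|$. By Lemma 6.1(b), we still have $x'=x+v$ with $\|v\|_x\to0$ and $N_t(x,v)\asymp\rho$, where $t=t_n$. Write
$$q=a_{-t}x,\quad q'=q+\bar v,\quad\alpha=\alpha_t(q),\quad x_r=u_{2^nr}x=a_tu_rq .$$

### 6.5. The drift

*Step 1: the vectors $\mathbf e$ and $\mathbf e'$ stay close.* Let $r$ be good for $p$; for instance, $r=0$ is. Then $u_rq\in K$, $\|\mathbf e\|_{x_r}\asymp1$ and $\|\mathbf e\|_{u_rq}\asymp\|\mathbf e\|_q$. By (6.4),
$$\alpha_t(u_rq)\asymp_K\|\mathbf e\|_q^{-1}\asymp_K\alpha .\tag{6.5}$$
Likewise $\|\mathbf e'\|_q\asymp_K\alpha^{-1}$, using Lemma 6.1(b).

Since $E$ is continuous on $K$ and $\|\bar v\|_q\to0$, we can write $\mathbf e'=k\mathbf e+w'$ with $\|w'\|_q=o(\alpha^{-1})$. By (6.2),
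$$[w']_q=[\mathbf e']_q\lesssim_Ke^{-t}\alpha^{-2}.$$
Now (6.1), applied at $u_rq$, gives $\|w'\|_{x_r}\to0$. Taking $r=0$ shows that $|k|\to1$. After changing the sign of $\mathbf e'$ if necessary,
$$\|\mathbf e'-\mathbf e\|_{x_r}\to0\quad\text{uniformly over }r\text{ good for }p.\tag{6.6}$$

*Step 2: the displacement.* Decompose
$$\bar v=e^{-2t}\,\Xi q+e^{-t}\alpha^{-1}\,\Omega+e^{-t}\,\Gamma .$$
Here $\Xi$ is a real $2\times2$ matrix, $\Gamma\in R_{\mathbb C}$, and $\Omega\in W_q\otimes\mathbb C$ is chosen with $\|\Omega\|_q=|\Omega|_q$. Since $1\le\alpha\le e^t$,
$$\max(\|\Xi\|,\|\Omega\|_q,\|\Gamma\|_q)\asymp N_t(x,v)\asymp\rho.\tag{6.7}$$
The surfaces $q$ and $q'$ have equal area, so
$$\operatorname{tr}\Xi=-e^{2t}\langle\bar v_1,\bar v_2\rangle=O(\alpha^{-2})\to0 .$$

The point $u_{2^nr}x'$ equals $x_r+a_tu_r\bar v$. We apply $a_tu_r$ to the three terms of $\bar v$. For the first term, conjugation by $a_t$ multiplies the upper right entry of $e^{-2t}u_r\Xi u_{-r}$ by $e^{2t}$, and the other entries tend to zero. For the other two terms, use the formula $a_tu_rw=e^t(w_1+rw_2)+ie^{-t}w_2$ together with (6.4) and (6.5).

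For $r$ good for $p$ we obtain, uniformly in the norm at $x_r$,
$$a_tu_r\bar v=s(r)\operatorname{Im}x_r+\tau(r)+\beta(r)\mathbf e+o(1),\tag{6.8}$$
where
$$s(r)=\Xi_{12}+r(\Xi_{22}-\Xi_{11})-r^2\Xi_{21},\qquad\tau(r)=\Gamma_1+r\Gamma_2,$$
$$\beta(r)\mathbf e=\alpha^{-1}\pi_{u_rq}(\Omega_1+r\Omega_2).$$
By (6.5),
$$|\beta(r)|\asymp_K\|\pi_{u_rq}(\Omega_1+r\Omega_2)\|_q.\tag{6.9}$$
Thus $b(r)=(s(r),\tau(r),\beta(r))\in\mathcal B$ has norm $O_K(\rho)$.

*Step 3: many times are good for both points.* Since $\rho$ is small in terms of $K$ and $\epsilon$, (2.1), (6.6) and (6.8) show that $u_{2^nr}p'\in Y$ whenever $r$ is good for $p$. So the points of $I_n(p,\theta)$ that are good for $p$ lie in $I_n(p',\theta)$.

Those among them that are not good for $p'$ have total length at most $\frac14|I_n(p',\theta)|\le\frac14|I_n(p,\theta)|$. Hence the set of $r$ good for both points has $m_n(p,\theta)$-measure at least $\frac12$.

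*Step 4: the limit.* Pass to a subsequence along which $\theta,p,q,\Xi,\Omega,\Gamma$ converge. By (6.6) with $r=0$, the points $p$ and $p'$ have the same limit in $\mathcal K$.

By (6.7), the limiting triple $(\Xi,\Omega,\Gamma)$ is nonzero. It satisfies $\operatorname{tr}\Xi=0$ and $\|\Omega\|_q=|\Omega|_q$. For this triple and almost every $r$, at least one of
$$s(r),\qquad\tau(r),\qquad\pi_{u_rq}(\Omega_1+r\Omega_2)\tag{6.10}$$
is nonzero. Indeed, if $\Xi\ne0$ or $\Gamma\ne0$, the corresponding polynomial is nonzero. If $\Omega\ne0$, then $\Omega\notin R_{\mathbb C}$, and Lemma 3.1 applies at the limit $q\in K$.

By Step 3 and property 3 of §6.4, the subsequential limits of times good for both points form a closed set of Lebesgue measure at least $\frac12$. Choose such a limit $r_*$ at which the triple (6.10) is nonzero. Pass to a subsequence with times $r\to r_*$ good for both points, such that
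$$u_{2^nr}p\to p_*\in\mathcal K,\qquad u_{2^nr}p'\to p_*'\in\mathcal K,\qquad b(r)\to b .$$
Continuity of $\pi$ on $K$ and (6.9) give $b\ne0$. Also $\|b\|\le\rho_1$, by the choice of $\rho$. By (6.6) and (6.8), $p_*'=b\cdot p_*$.

Finally, (L2) and continuity of $\eta$ on $\mathcal K$ give
$$\eta_{p_*}=\lim\eta_p=\lim\eta_{p'}=\eta_{p_*'} .$$
By (L1), $b\in\Lambda_{p_*}$. This contradicts the choice of $\mathcal K$ and proves Theorem A. ∎

## 7. Proofs of Theorems B and C

**Proof of Theorem B.** We induct on $n$, the case $n=1$ being trivial. After a translation, the marginal $\zeta$ on $Z=M_1\times\dots\times M_{n-1}$ is $G$-invariant.

By Theorem A, the joining is either $\zeta\otimes\mu_n$ or finite over $Z$. In the first case it is $P$-invariant. In the second case, Proposition 4.4(a) makes it $P$-invariant after a translation by an element of $\mathcal C_n$. In both cases it is then affine, by §2.4.

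For the statement about maps, apply this and Lemma 4.3 to the graph joining. ∎

**Proof of Theorem C.** By Mirzakhani [Mi], $\mathsf E^g$ is measurably isomorphic to the horocycle flow on the space $\mathcal Q_g$ of area-one quadratic differentials, with Masur–Veech measure.

Lift the joining to the loci $M_{g_i}$ of orientation double covers of the principal strata. These loci are admissible, with $R=0$ and $V=H^1_-$ of dimension $6g_i-6$. By Theorem B we may shift each coordinate along the flow and assume that the lifted joining is affine.

By Lemma 4.3, its blocks are independent. Two coordinates in the same block are not independent, since their joint law is carried by proper linear subspaces. It remains to show that a non-product affine joining $\omega$ of $M_g$ and $M_{g'}$ has $g=g'$ and projects to the diagonal of $\mathcal Q_g\times\mathcal Q_g$.

Apply Lemma 4.3 in both directions. Then $\omega$ is finite over each factor and is locally the graph of a symplectic isomorphism $\phi:V_1\to V_2$. In particular $g=g'$. The map $\phi$ is a $G$-equivariant tensor over $\omega$.

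*The map $\phi$ preserves the Hodge structures.* Let $*_i$ be the Hodge star on $V_i$. By the fixed part theorem, applied to $\phi$ extended by zero on $H^1_+$, the symplectic map $\phi^{-1}*_2\phi\,*_1^{-1}$ is $G$-equivariant. It is the identity on the tautological plane.

Since $\omega$ is finite over the first factor, §2.3 shows that the restriction of this map to $W$ commutes with $\mathrm{Sp}(W)$. So the restriction is $\pm1$. Positivity of the Hodge inner products excludes $-1$. Thus $\phi$ maps $H^{1,0}_-$ onto $H^{1,0}_-$.

*The map $\phi$ comes from a mapping class.* In period coordinates, $\phi$ defines an area-preserving biholomorphism $\Phi$ between open subsets of the cotangent bundle of Teichmüller space. In these coordinates, the tangent space to the cotangent fibre is $H^{1,0}_-$. The canonical one-form at $x$ is a constant multiple of $v\mapsto\langle x,v\rangle$; see [BKN].

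So $\Phi$ preserves both the fibres and the canonical one-form. It is therefore the cotangent lift of a local biholomorphism $f$ of Teichmüller space.

For $S$ in an open set, $\Phi$ thus gives a complex-linear isomorphism $Q(S)\to Q(f(S))$ of spaces of quadratic differentials that preserves the $L^1$ norm on an open set. This norm is real-analytic off a complex hypersurface, so the isomorphism is an isometry. By Royden's theorem [Ro, Theorem 1], the existence of such an isometry implies that $S$ and $f(S)$ are conformally equivalent.

The mapping class group is countable, so by Baire's theorem and the identity theorem $f$ is the restriction of a mapping class. Hence $\omega$ projects to the diagonal. This proves the classification.

Disjointness in different genera is immediate, and the claim about the centralizer follows by considering graph joinings. Finally, take a factor containing a set of measure strictly between $0$ and $1$. The relative product over this factor gives no weight to the product joining. It also gives none to the graphs of $\mathsf E_s$ with $s\ne0$, since these maps are ergodic and would have to fix that set. So the relative product is the diagonal, and the factor is the whole system. ∎
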